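\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathcal{P}}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Omega Results for M\"obius Exponential Sums]
{Omega Results for Exponential Sums with the M\"obius and Liouville Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that $\max_\alpha|\sum_{n\le x}\mu(n)e(n\alpha)|$ is not
$O(\sqrt x)$, and that the bound $O(\sqrt x)$ already fails for some fixed $\alpha$.
We also obtain $\Omega$-bounds for rational $\alpha$, for the Liouville function and
for polynomial phases.
\end{abstract}

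\maketitle

\section{Introduction}
Let $\mu(n)$ be the M\"obius function, let $e(t)=e^{2\pi it}$, and put
\[S(x,\alpha)=\sum_{n\le x}\mu(n)e(n\alpha).\]
Thus $S(x,0)$ is the Mertens function. Davenport \cite{dav} proved that
$S(x,\alpha)\ll_A x(\log x)^{-A}$ uniformly in $\alpha$, and one expects that
\[\max_\alpha|S(x,\alpha)|\ll x^{1/2+\epsilon}\quad\text{for every }\epsilon>0.\]
Under the generalized Riemann hypothesis, Hajela and Smith \cite{HS} obtained the
exponent $5/6+\epsilon$, and Baker and Harman \cite{BH} lowered it to $3/4+\epsilon$.

Our question is whether the expected bound can hold with $\epsilon=0$. Parseval's
identity shows that the maximum is at least $(\sqrt6/\pi+o(1))\sqrt x$. Following the
disproof of the Mertens conjecture by Odlyzko and te Riele \cite{OtR}, Hurst
\cite{hurst} showed that
\[\limsup_{x\to\infty}\frac{|S(x,0)|}{\sqrt x}>1.837.\]
Ingham \cite{ing} proved that this upper limit is infinite if the positive ordinates
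of the zeros of $\zeta(s)$ are linearly independent over $\Q$. To our knowledge, no
unconditional lower bound for $\max_\alpha|S(x,\alpha)|$ has gone beyond a constant
multiple of $\sqrt x$. Such a bound has to use some special property of $\mu$, since
the uniform estimate $O(\sqrt x)$ is true for the Rudin--Shapiro sequence \cite{rud}
and for the multiplicative function $\tau(n)n^{-11/2}$ formed from Ramanujan's function
\cite{jut}. We show that this estimate is false for $\mu$.\footnote{We write $\log_j$
for the $j$-fold iterated logarithm, and $\omega(q)$ for the number of distinct primes
dividing $q$.}

\begin{thm}\label{thm:mobius}
For every $c<\log2$,
\[\max_\alpha|S(x,\alpha)|
=\Omega\left(\sqrt x\,\exp\Big(c\,\frac{\log_3x}{\log_4x}\Big)\right).\]
\end{thm}
In particular,
\[\limsup_{x\to\infty}\ \max_\alpha\frac{|S(x,\alpha)|}{\sqrt x}=\infty.\]

Comparison with random signs \cite{SZ} suggests that the true order is
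$\sqrt{x\log x}$. Our method does not come close to this. It also leaves open the
unboundedness of $S(x,0)/\sqrt x$.

The proof runs as follows. If the theorem fails, a smoothed form of
$e^{-u/2}S(e^u,a/q)$ is given, for large $u$, by an exponential sum over zeros of
Dirichlet $L$-functions. We know almost nothing about its coefficients. However, the sum
also makes sense for negative $u$, and at $u=-\log q$ the functional equation evaluates
it. The additive twist contributes one Gauss sum and the root number of $1/L(s,\chi)$
contributes the same Gauss sum again. The value is therefore essentially a normalized
Kloosterman sum modulo $q$, which can be nearly as large as $2^{\omega(q)}$. A comparable
value must then recur at a large positive $u$.

The smoothing goes back to Ingham \cite{ing}. Evaluating a sum over zeros outside the
range of the explicit formula and then using almost periodicity is a device of Jurkat
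\cite{jur} and of Anderson and Stark \cite{AS}. The closest earlier result that we know
is due to Kaczorowski \cite{kac}, who obtained the bound $\Omega(\sqrt x\log_3x)$ for the
nonlinear twist $\sum_{n\le x}\mu(n)(\cos(x/n)-1)$.

The same argument has several further consequences, which are proved in
Section~\ref{sec:applications}. Put
\[m(\alpha)=\limsup_{x\to\infty}\frac{|S(x,\alpha)|}{\sqrt x}.\]

\begin{thm}[A Single Frequency]\label{thm:single}
There is a real number $\alpha$ with $m(\alpha)=\infty$. More precisely, either
$m(\alpha)=\infty$ for some rational $\alpha$, or $m(\alpha)=\infty$ on a dense
$G_\delta$ subset of $\R$.
\end{thm}

\begin{thm}[Rational Frequencies]\label{thm:rational}
For $0<\delta<1$ and every integer $q\ge1$,
\[\max_{a\bmod q}m(a/q)\gg_\delta(2-\delta)^{\omega(q)}.\]
\end{thm}

\begin{thm}[Liouville Function]\label{thm:liouville}
Let $\lambda(n)$ be the Liouville function. For every $c<\log 2$,
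\[\max_\alpha\Big|\sum_{n\le x}\lambda(n)e(n\alpha)\Big|
=\Omega\left(\sqrt x\,\exp\Big(c\,\frac{\log_3x}{\log_4x}\Big)\right).\]
\end{thm}

For phases of higher degree we gain a power of $\log_2x$.

\begin{thm}[Polynomial Phases]\label{thm:poly}
Let $f=\mu$ or $f=\lambda$, let $d\ge2$, and let $c<\frac12-\frac1{d+1}$. Then
\[\max_{\substack{P\in\R[X]\\ \deg P\le d}}\Big|\sum_{n\le x}f(n)e(P(n))\Big|
=\Omega\left(\sqrt x\,(\log_2x)^c\right).\]
\end{thm}

All five theorems are unconditional. The next section isolates the analytic part of the
argument.

\section{Large Values of Sums over Poles}
Let $\Phi(z)$ be meromorphic in a neighbourhood of the strip $|\re z|\le1/4$. Assume
that, for some integer $A\ge2$ and some $B>0$,
\begin{equation}\label{eq:Phi}
|\Phi(\sigma+it)|\le B|\sigma|^{-3}(1+|t|)^{-A-2}\qquad(0<|\sigma|\le1/4).
\end{equation}
In particular, all poles of $\Phi$ in the strip are purely imaginary. Define
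\[F_\pm(u)=\frac1{2\pi i}\int_{\re z=\pm\sigma}\Phi(z)e^{zu}\d z,
\qquad F=F_+-F_-.\]
The integrals do not depend on $\sigma\in(0,1/4]$. The choices $\sigma=1/(4+|u|)$ and
$\sigma=1/4$ give
\begin{equation}\label{eq:growth}
F_\pm^{(j)}(u)\ll B(1+|u|)^3\quad(0\le j\le A),\qquad F_\pm(u)\ll Be^{\pm u/4}.
\end{equation}

\subsection{Convolution Formula}
Fix a smooth even function $h$, compactly supported in $(-1,1)$ and equal to $1$ near
$0$. For $T\ge1$ put
\[k(v)=\frac1{2\pi}\int_{-\infty}^{\infty}h(t)e^{itv}\d t,\qquad k_T(v)=Tk(Tv).\]
Then $k$ is a Schwartz function with $\int k(v)\d v=1$ and $\int v^jk(v)\d v=0$ for
$j\ge1$.

By an \emph{exponential polynomial of order at most $N$} we mean a finite sum
$\sum_\gamma p_\gamma(u)e^{i\gamma u}$, where the $\gamma$ are real and the $p_\gamma$
are polynomials with $\sum_\gamma(1+\deg p_\gamma)\le N$. The following lemma is a form
of Ingham's argument \cite{ing} which allows multiple poles.

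\begin{lem}\label{lem:convolution}
Suppose that $\Phi$ has at most $N$ poles on the segment $[-iT,iT]$, counted with
multiplicity. Then $F*k_T$ is an exponential polynomial of order at most $N$.
\end{lem}

\begin{proof}
For $0<\sigma\le1/4$ we have
\[e^{\mp\sigma u}F_\pm(u)=\frac1{2\pi}\int_{-\infty}^{\infty}\Phi(\pm\sigma+it)e^{itu}\d t.\]
By \eqref{eq:growth}, the left side is $\ll B(1+|u|)^3$ uniformly in $\sigma$. Convolving
with $k_T$ and using dominated convergence, we get
\[F*k_T(u)=\lim_{\sigma\to0^+}\frac1{2\pi}\int_{-T}^{T}
\big(\Phi(\sigma+it)-\Phi(-\sigma+it)\big)h(t/T)e^{itu}\d t.\]
Near $[-iT,iT]$, write $\Phi$ as the sum of its principal parts and a holomorphic
function. The holomorphic function contributes nothing to the limit. For a term
$(z-i\gamma)^{-j}$ we use the identity
\[\frac1{(\sigma+it-i\gamma)^{j}}-\frac1{(-\sigma+it-i\gamma)^{j}}
=\int_{-\infty}^{\infty}\frac{v^{j-1}}{(j-1)!}e^{i\gamma v-\sigma|v|}e^{-itv}\d v.\]
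It shows that this term contributes
\[\frac1{(j-1)!}\int_{-\infty}^{\infty}(u-v)^{j-1}e^{i\gamma(u-v)}k_T(v)\d v,\]
which is $e^{i\gamma u}$ times a polynomial of degree less than $j$.
\end{proof}

\subsection{Recurrence of Large Values}
For large positive $u$ the function $F_-(u)$ is negligible. A large value of $F$ at a
negative point should therefore reappear as a large value of $F_+$. Our main tool makes
this quantitative.

\begin{thm}\label{thm:main}
Let $T\ge1$ and $u_0\le0$. Let $N\ge1$ be an integer such that $\Phi$ has at most $N$
poles on $[-iT,iT]$, counted with multiplicity, and put
\[T_1=2(2T+|u_0|)(200N^3)^{N+1}.\]
Then, with an absolute constant $c_0>0$,
\[\max_{T\le u\le T_1}|F_+(u)|\ge c_0|F(u_0)|+O_A\big(B(1+|u_0|)^3T^{-A}\big).\]
\end{thm}

\begin{rmk}
The range of $u$ depends on the number of poles, but not on their residues or spacing.
For this reason we shall need no lower bounds for $|L'(\rho,\chi)|$ at the zeros $\rho$.
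\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}
We first treat exponential polynomials. The proof combines Dirichlet's approximation
theorem with an annihilating polynomial, as in Tur\'an's power sum method.

\begin{lem}\label{lem:recurrence}
Let $P$ be an exponential polynomial of order at most $N$, where $N\ge1$. For any
$u_0\in\R$ and $L>0$ there is a $u$ such that
\[L\le u-u_0\le(200N^3)^{N+1}L\qquad\text{and}\qquad|P(u)|\ge\tfrac15|P(u_0)|.\]
\end{lem}

\begin{proof}
Put $K=4N^2$, and let $Q$ be a real polynomial of degree less than $N$. By Markov's
inequality, $\max_{[0,K]}|Q'|\le\frac12\max_{[0,K]}|Q|$. Every point of $[0,K]$ is within
distance $1$ of one of $1,\dots,K$, so
\[|Q(0)|\le\max_{[0,K]}|Q|\le2\max_{1\le j\le K}|Q(j)|.\]
By the Hahn--Banach theorem there are real $c_1,\dots,c_K$ with $\sum|c_j|\le2$ such that
$Q(0)=\sum c_jQ(j)$ for all such $Q$. Hence
\[R_0(z)=1-\sum_{j=1}^Kc_jz^j\]
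is divisible by $(z-1)^N$.

Write $\|\cdot\|$ for the sum of the absolute values of the coefficients of a polynomial.
Exact division by $z-1$ replaces the coefficients by their partial sums, up to sign.
Therefore
\begin{equation}\label{eq:division}
\big\|R_0(z)(z-1)^{-l}\big\|\le3K^l\qquad(0\le l\le N).
\end{equation}

List the frequencies of $P$ as $\gamma_1,\dots,\gamma_N$, with each $\gamma$ repeated
$1+\deg p_\gamma$ times and with zeros added if necessary. By Dirichlet's theorem there
is a multiple $\tau$ of $L$ with $L\le\tau\le(200N^3)^NL$ such that the numbers
$z_l=e^{i\gamma_l\tau}$ satisfy
\[|z_l-1|\le\eta:=\frac{2\pi}{200N^3}\qquad(1\le l\le N).\]
Consider the polynomial
\[R(z)=R_0(z)\prod_{l=1}^N\frac{z-z_l}{z-1}
=R_0(z)\prod_{l=1}^N\Big(1+\frac{1-z_l}{z-1}\Big)=\sum_{j=0}^Kr_jz^j.\]
Expanding the product and using \eqref{eq:division}, we find
\[\|R-R_0\|\le3\big((1+K\eta)^N-1\big)\le3(e^{\pi/25}-1)<\tfrac12.\]
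Thus $|r_0|\ge1/2$ and $\sum_{j\ge1}|r_j|\le5/2$. The sequence $j\mapsto P(u_0+j\tau)$
satisfies the linear recurrence with characteristic polynomial $\prod_l(z-z_l)$, and this
polynomial divides $R$. Consequently
\[\sum_{j=0}^Kr_jP(u_0+j\tau)=0.\]
So $|P(u_0+j\tau)|\ge|P(u_0)|/5$ for some $1\le j\le K$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $P=F*k_T$. Expand $F(u_0-v)$ by Taylor's theorem, with a remainder of order $A$. By
\eqref{eq:growth} and the vanishing of the moments of $k$,
\begin{align*}
P(u_0)-F(u_0)&\ll B\int_{-\infty}^{\infty}|v|^A(1+|u_0|+|v|)^3|k_T(v)|\d v\\
&\ll_A B(1+|u_0|)^3T^{-A}.
\end{align*}
Lemmas~\ref{lem:convolution} and~\ref{lem:recurrence}, with $L=2T+|u_0|$, give a point
$u\in[2T,T_1/2]$ at which $|P(u)|\ge|P(u_0)|/5$.

We now bound $P(u)=\int F(u-v)k_T(v)\d v$ from above. Since $k$ is a Schwartz function,
\eqref{eq:growth} shows that the range $|v|>u/2$ contributes $O_A(BT^{-A})$. For
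$|v|\le u/2$ we have $u-v\in[T,T_1]$, and so $F_-(u-v)\ll Be^{-T/4}$. Hence
\[|P(u)|\le\|k\|_{L^1}\max_{[T,T_1]}|F_+|+O_A(BT^{-A}).\]
The theorem follows with $c_0=1/(5\|k\|_{L^1})$.
\end{proof}

\section{Applications}\label{sec:applications}
We first specialize Theorem~\ref{thm:main} to twists of $\mu$ by periodic functions. Each
application then comes from a suitable choice of the twist.

\subsection{Periodic Twists}
Let $q\ge3$, and let $\PP_q$ be the linear span of the primitive Dirichlet characters
modulo $q$. We write $\bar n$ for the inverse of $n$ modulo $q$. For $g\in\PP_q$ put
\[g^*(n)=\frac1{\sqrt q}\sum_{\substack{b\bmod q\\(b,q)=1}}g(b)\,e\Big(\frac{n\bar b}q\Big).\]
If $\chi$ is primitive, then $\chi^*=q^{-1/2}\tau(\bar\chi)\chi$, where $\tau(\bar\chi)$
is the Gauss sum. Hence $g\mapsto g^*$ is a unitary map of $\PP_q$.

Fix a real smooth function $W$, compactly supported in $(-1/2,1/2)$, such that
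\[W(0)=1,\qquad\widehat W(1/2)=0,\qquad\text{where }\
\widehat W(z)=\int_{-\infty}^{\infty}W(v)e^{-zv}\d v.\]
For $\kappa\in\{0,1\}$ put
\[X_\kappa(z)=\pi^z\,\frac{\Gamma(\frac14+\frac\kappa2-\frac z2)}
{\Gamma(\frac14+\frac\kappa2+\frac z2)},\qquad
w_\kappa(v)=\frac1{2\pi i}\int_{\re z=1}\widehat W(z)X_\kappa(z)e^{zv}\d z.\]
The only possible pole of $X_\kappa$ in $-1/4\le\re z\le1$ is a simple one at $z=1/2$. So
$\widehat WX_\kappa$ is holomorphic in this strip, and by Stirling's formula it decays
faster than any power of $|\im z|$. It follows that
\begin{equation}\label{eq:w}
w_\kappa^{(j)}(v)\ll\min(e^v,e^{-v/4})\qquad(j=0,1,2).
\end{equation}
For a bounded sequence $(a_n)$, partial summation gives
\begin{equation}\label{eq:partial}
\sum_{n\ge1}\frac{a_n}{\sqrt n}\,w_\kappa(u-\log n)
=\int_0^\infty\Big(e^{-v/2}\sum_{n\le e^v}a_n\Big)
\big(\tfrac12w_\kappa+w_\kappa'\big)(u-v)\d v.
\end{equation}

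If $g\in\PP_q$ has parity $\kappa$, that is $g(-n)=(-1)^\kappa g(n)$, we define
\begin{align*}
F_g(u)&=\sum_{n\ge1}\frac{\mu(n)g(n)}{\sqrt n}\,w_\kappa(u-\log n),\\
D_g(Y)&=\sum_{(n,q)=1}\frac{\mu(n)g^*(\bar n)}{\sqrt n}\,W\Big(\log\frac nY\Big).
\end{align*}
Since $\log2>1/2$, we have $D_g(1)=g^*(1)$.

\begin{lem}\label{lem:duality}
Let $g\in\PP_q$ have parity $\kappa$ and satisfy $|g|\le\sqrt q$. Suppose that
\begin{equation}\label{eq:weak}
|S(x,a/q)|\le B_0\sqrt x\,(1+\log x)^2\qquad(x\ge1,\ a\in\Z).
\end{equation}
Then for $Y\ge1$, $T\ge2$ and any integer $A\ge2$,
\[|D_g(Y)|\le C\max_{T\le u\le T_2}|F_g(u)|+C+O_A\big(B_0q(\log qY)^3T^{-A}\big),\]
where $T_2=(1+\log Y)\exp(CqT\log^2(qT))$ and $C$ is an absolute constant. In particular,
\begin{equation}\label{eq:limsup}
|D_g(Y)|\le C\limsup_{u\to\infty}|F_g(u)|+C.
\end{equation}
\end{lem}

\begin{proof}
Write $g=\sum_\chi c_\chi\chi$, where $\chi$ runs over the primitive characters of parity
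$\kappa$. For $\re s>1$ put
\begin{align*}
G(s)&=\sum_{n\ge1}\frac{\mu(n)g(n)}{n^s}=\sum_\chi\frac{c_\chi}{L(s,\chi)},\\
\widetilde G(s)&=\sum_{(n,q)=1}\frac{\mu(n)g^*(\bar n)}{n^s}
=\sum_\chi\frac{\tau(\bar\chi)}{\sqrt q}\,\frac{c_\chi}{L(s,\bar\chi)}.
\end{align*}
Both functions are meromorphic in the plane. The functional equation of $L(s,\chi)$
\cite[Chapter 10]{MV} can be written as
\[\frac{X_\kappa(z)}{L(\frac12+z,\chi)}
=\frac{\tau(\bar\chi)}{i^\kappa\sqrt q}\,\frac{q^z}{L(\frac12-z,\bar\chi)}.\]
We may therefore define
\begin{equation}\label{eq:fe}
\Phi(z)=\widehat W(z)X_\kappa(z)G(\tfrac12+z)
=i^{-\kappa}\,\widehat W(z)\,q^z\,\widetilde G(\tfrac12-z).
\end{equation}

A $q$-periodic function $\varphi$ is a linear combination of the functions $e(an/q)$. By
Cauchy--Schwarz and Parseval, the absolute values of the coefficients have sum at most
$(\sum_{n\bmod q}|\varphi(n)|^2)^{1/2}$. This is at most $q$ both for $g(n)$ and for
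$1_{(n,q)=1}g^*(\bar n)$. By \eqref{eq:weak} and partial summation, $G$ and
$\widetilde G$ are therefore holomorphic for $\re s>1/2$, and
\[G(s),\ \widetilde G(s)\ll B_0q\,|s|\,(\re s-\tfrac12)^{-3}
\qquad(\tfrac12<\re s\le\tfrac32).\]
We use the first expression in \eqref{eq:fe} when $\re z>0$ and the second when
$\re z<0$. This gives \eqref{eq:Phi} with $B\ll_AB_0q$. The poles of $\Phi$ on $[-iT,iT]$
come from zeros of the $L(s,\chi)$, so their number, with multiplicity, is
$O(qT\log(qT))$ \cite[Chapter 14]{MV}.

Moving the two lines of integration to $\re z=\pm1$ and integrating term by term, we
obtain $F_+=F_g$ and
\[F_-(u)=i^{-\kappa}\sum_{(n,q)=1}\frac{\mu(n)g^*(\bar n)}{\sqrt n}\,W(u+\log qn).\]
Take $u_0=-\log qY$. Then $F_-(u_0)=i^{-\kappa}D_g(Y)$, while \eqref{eq:w} gives
\[F_+(u_0)\ll\frac{\sqrt q}{qY}\sum_{n\ge1}n^{-3/2}\ll1.\]
The first assertion now follows from Theorem~\ref{thm:main}. Letting $T\to\infty$ gives
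\eqref{eq:limsup}.
\end{proof}

Let $d\ge1$ and $1\le H\le\sqrt q$. We say that $g\in\PP_q$ has \emph{type $(d,H)$} if,
for all $n$ coprime to $q$,
\[g(n)=\sum_jc_j\,e\Big(\frac{P_j(n)}q\Big),\qquad
P_j\in\Z[X],\quad\deg P_j\le d,\quad\sum_j|c_j|\le H.\]
The function $n\mapsto g(rn)$ has the same type when $(r,q)=1$. So do the even and odd
parts of $g$, and for one of these two parts the value $|g^*(1)|$ is reduced by a factor
of at most $2$. Put
\[\varrho(q)=\prod_{p\mid q}(1-p^{-1/2})^{-1}.\]
We remove coprimality conditions by means of the identities
\begin{equation}\label{eq:coprime}
\mu(n)1_{(n,q)=1}=\sum_{\substack{r\mid n\\ r\mid q^\infty}}\mu\Big(\frac nr\Big),\qquad
\lambda(n)1_{(n,q)=1}=\sum_{r\mid(n,q)}\mu^2(r)\lambda\Big(\frac nr\Big).
\end{equation}
Here $r\mid q^\infty$ means that every prime factor of $r$ divides $q$, so that
$\sum_{r\mid q^\infty}r^{-1/2}=\varrho(q)$.

\begin{lem}\label{lem:majorant}
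Let $f=\mu$ or $f=\lambda$, and let $d\ge1$. Let $V:[0,\infty)\to[1,\infty)$ be
differentiable with $0\le V'(u)/V(u)\le1/(1+u)$. Suppose that
\begin{equation}\label{eq:hyp}
\Big|\sum_{n\le e^u}f(n)e(P(n))\Big|\le e^{u/2}V(u)
\end{equation}
for all $u\ge0$ and all real polynomials $P$ of degree at most $d$. Then for every
$\delta>0$, every $q\ge3$ and every $g\in\PP_q$ of type $(d,H)$,
\[|g^*(1)|\ll_{\delta,V}H\varrho(q)(\log q)\,V\big(\exp(q^{1+\delta})\big).\]
\end{lem}

\begin{proof}
We may assume that $g$ has a parity $\kappa$. Since $|g^*(1)|\le H\sqrt q$, we may also
assume that $q$ is large. Note that $V(u+v)\le V(u)(1+v)$ for $u,v\ge0$.

The bound \eqref{eq:weak} holds with $B_0=V(0)$. This is immediate if $f=\mu$. If
$f=\lambda$, we use
\begin{equation}\label{eq:mulambda}
\mu(n)=\sum_{r^2\mid n}\mu(r)\lambda(n/r^2),
\end{equation}
which gives $|S(x,\alpha)|\le\sqrt x\,V(\log x)\sum_{r\le\sqrt x}1/r$. We apply
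Lemma~\ref{lem:duality} with $Y=1$, $T=q^{\delta/2}$ and $A>4/\delta$. Then
$T_2\le\exp(q^{1+\delta})$ and the error term is bounded. It remains to prove that
\begin{equation}\label{eq:Fbound}
F_g(u)\ll_V Z\log q\quad(u\ge0),\qquad\text{where }Z=H\varrho(q)V(u).
\end{equation}

For $(b,q)=1$ put
\[E_b(v)=\sum_{n\ge1}\frac{f(n)g(b^2n)}{\sqrt n}\,w_\kappa(v-\log n).\]
This depends only on $b$ modulo $q$. By \eqref{eq:coprime} and \eqref{eq:hyp},
\[\Big|\sum_{n\le e^v}f(n)g(b^2n)\Big|\le H\varrho(q)e^{v/2}V(v)\qquad(v\ge0).\]
Hence \eqref{eq:w} and \eqref{eq:partial} give
\[E_b(v)\ll Z,\qquad E_b'(v)\ll Z\qquad(-\infty<v\le u).\]
If $f=\mu$, then $F_g=E_1$ and \eqref{eq:Fbound} follows.

If $f=\lambda$, then \eqref{eq:mulambda} gives
\[F_g(u)=\sum_{(r,q)=1}\frac{\mu(r)}r\,E_r(u-2\log r),\]
the rearrangement being justified by \eqref{eq:w}. The terms with $r\le q^3$ contribute
$O(Z\log q)$. We split the other terms into residue classes $b$ modulo $q$. By
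\eqref{eq:weak},
\[\sum_{\substack{r\le t\\ r\equiv b\bmod q}}\mu(r)\ll_Vt^{2/3}.\]
The function $t^{-1}E_b(u-2\log t)$ is $O(Z/t)$ and has derivative $O(Z/t^2)$. By partial
summation, the terms with $r>q^3$ in each class contribute $O_V(Z/q)$. This proves
\eqref{eq:Fbound}.
\end{proof}

\subsection{Linear Phases}(Proof of Theorems~\ref{thm:mobius} and~\ref{thm:liouville})

For a prime $p$ and $p\nmid a$, let
\[\Kl(a;p)=\frac1{\sqrt p}\sum_{b=1}^{p-1}e\Big(\frac{ab+\bar b}p\Big),\]
where the inverse is taken modulo $p$. These numbers are real, and they lie in $[-2,2]$ by
Weil's bound. Katz \cite[Chapter 13]{katz} proved that, as $p\to\infty$, they become
equidistributed for the measure $\frac1{2\pi}\sqrt{4-t^2}\d t$. In particular
$\max_a\Kl(a;p)\to2$. So, given $0<\delta<1$, there is a $p_0\ge2$ such that every prime
$p>p_0$ has a nonzero residue $t_p$ with
\begin{equation}\label{eq:local}
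\Kl(t_p;p)-\frac1{(p-1)\sqrt p}\ge\frac{2-\delta}{(1-p^{-1})(1-p^{-1/2})}.
\end{equation}

Let $q>1$ be a product of distinct primes exceeding $p_0$. Write
$1/q\equiv\sum_{p\mid q}b_p/p\pmod1$ with $p\nmid b_p$, and choose $a_p$ with
$a_pb_p\equiv t_p\pmod p$. Put
\[g(n)=\prod_{p\mid q}1_{p\nmid n}\Big(e\Big(\frac{a_pn}p\Big)+\frac1{p-1}\Big).\]
The factor at $p$ has sum zero over the reduced residues modulo $p$, so it is a
combination of non-principal characters modulo $p$. Hence $g\in\PP_q$, and $g$ has type
$(1,H)$ with $H=q/\phi(q)\le\sqrt q$. By the Chinese remainder theorem and
\eqref{eq:local},
\begin{equation}\label{eq:large}
g^*(1)=\prod_{p\mid q}\Big(\Kl(t_p;p)-\frac1{(p-1)\sqrt p}\Big)
\ge(2-\delta)^{\omega(q)}H\varrho(q).
\end{equation}

Suppose now that Theorem~\ref{thm:mobius} or Theorem~\ref{thm:liouville} fails for some
$c<\log2$. We may assume that $c>0$. Then the hypotheses of Lemma~\ref{lem:majorant} hold
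for the corresponding $f$, with $d=1$ and
\[V(u)=C_1\exp\Big(c\,\frac{\log_2(u+C_2)}{\log_3(u+C_2)}\Big),\]
where $C_1$ and $C_2$ are large constants. That lemma and \eqref{eq:large} give
\[(2-\delta)^{\omega(q)}\ll(\log q)\,V\big(\exp(q^{1+\delta})\big).\]
We take $q=\prod_{p_0<p\le y}p$ and let $y\to\infty$. By the prime number theorem,
$\log q\sim y$ and $\omega(q)\sim y/\log y$. Taking logarithms, we obtain
$\log(2-\delta)\le c(1+\delta)$. This is false for small $\delta$, and both theorems
follow.

\subsection{Rational Frequencies}(Proof of Theorem~\ref{thm:rational})

Put $M=\max_am(a/q)$. We may assume that $M$ is finite, and we have $M\ge m(0)>1$ by
\cite{OtR}. Replacing $q$ by a divisor does not increase $M$. It is therefore enough to
treat the case in which $q>1$ is a product of distinct primes exceeding $p_0$.

Since $M$ is finite, \eqref{eq:weak} holds with some $B_0$ depending on $q$. Let $g$ be
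the even or the odd part of the function in \eqref{eq:large}, chosen so that
\[|g^*(1)|\ge\tfrac12(2-\delta)^{\omega(q)}H\varrho(q).\]
By \eqref{eq:coprime} and dominated convergence in the sum over $r\mid q^\infty$,
\[\limsup_{x\to\infty}\frac1{\sqrt x}\Big|\sum_{n\le x}\mu(n)g(n)\Big|\le H\varrho(q)M.\]
Hence $\limsup_{u\to\infty}|F_g(u)|\ll H\varrho(q)M$ by \eqref{eq:w} and
\eqref{eq:partial}. Now \eqref{eq:limsup} with $Y=1$ gives
$(2-\delta)^{\omega(q)}\ll M$, as required.

\subsection{A Single Frequency}(Proof of Theorem~\ref{thm:single})

Here we take $q$ prime, and we make many terms of $D_g(Y)$ large at once with a
resonator. We use the following estimate of Fouvry, Kowalski and Michel
\cite[Section 3]{FKM}. Let $c_1,\dots,c_l$ be nonzero residues modulo the prime $q$ and
let $j\in\Z$. If $q\nmid j$, or if some residue occurs an odd number of times among the
$c_i$, then
\begin{equation}\label{eq:FKM}
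\sum_{a=1}^{q-1}\Kl(c_1a;q)\cdots\Kl(c_la;q)\,e(ja/q)\ll_l\sqrt q.
\end{equation}

Assume that $m(\alpha)$ is finite for every rational $\alpha$. Then \eqref{eq:weak} holds
for every $q$, with $B_0$ depending on $q$. The set on which $m$ is finite is the union,
over positive integers $M$, of the closed sets
\[\mathcal E_M=\{\alpha:|S(x,\alpha)|\le M\sqrt x\text{ for all }x\ge1\}.\]
By Baire's theorem it suffices to show that no $\mathcal E_M$ contains an interval.
Suppose that $\mathcal E_M$ contains an open interval $I$, which by periodicity we may
take inside $(0,1)$. After increasing $M$, we may also assume that $0\in\mathcal E_M$.

For a prime $q\ge3$ and $a/q\in I$, put
\[g_a(n)=1_{q\nmid n}\Big(\cos\frac{2\pi an}q+\frac1{q-1}\Big).\]
This is an even function in $\PP_q$, and for $q\nmid n$,
\begin{equation}\label{eq:ga}
g_a^*(n)=\tfrac12\Kl(an;q)+\tfrac12\Kl(-an;q)+O(q^{-3/2}).
\end{equation}
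By \eqref{eq:coprime},
\[\sum_{n\le x}\mu(n)g_a(n)=\re S(x,a/q)+\frac{S(x,0)}{q-1}
+\frac q{q-1}\sum_{j\ge1}S(x/q^j,0)\ll M\sqrt x.\]
Thus $F_{g_a}(u)\ll M$ by \eqref{eq:w} and \eqref{eq:partial}. From \eqref{eq:limsup} we
get
\begin{equation}\label{eq:Dbound}
D_{g_a}(Y)\ll M\qquad(Y\ge1,\ a/q\in I),
\end{equation}
with an absolute implied constant.

Fix a large $Y$ and put $\beta_n=\mu(n)n^{-1/2}W(\log(n/Y))$. Then $\beta_n=0$ for $n>2Y$,
and $\sum_n|\beta_n|\gg\sqrt Y$. Fix a smooth function $\psi\ge0$, compactly supported in
$I$, with integral $1$. For a prime $q>4Y$ and $1\le a<q$, define the resonator
\[\mathcal R(a)=\psi(a/q)\prod_{n\le2Y}\Big(1+\tfrac12\sgn(\beta_n)\Kl(a\bar n;q)\Big).\]
It is non-negative by Weil's bound. The residues $\pm\bar n$ with $n\le2Y$ are distinct
modulo $q$. We expand the product, expand $\psi$ in its Fourier series, and apply
\eqref{eq:FKM} together with the elementary identity $\sum_a\Kl(a;q)^2=q-1-1/q$. For
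$n\le2Y$ this gives
\begin{align*}
\sum_a\mathcal R(a)&=q+O_{Y,\psi}(\sqrt q),\\
\sum_a\mathcal R(a)\Kl(a\bar n;q)&=\tfrac12\sgn(\beta_n)\,q+O_{Y,\psi}(\sqrt q),\\
\sum_a\mathcal R(a)\Kl(-a\bar n;q)&=O_{Y,\psi}(\sqrt q).
\end{align*}
In view of \eqref{eq:ga}, as $q\to\infty$ through the primes,
\[\frac{\sum_a\mathcal R(a)D_{g_a}(Y)}{\sum_a\mathcal R(a)}
\longrightarrow\frac14\sum_n|\beta_n|\gg\sqrt Y.\]
For $Y$ large in terms of $M$ this contradicts \eqref{eq:Dbound}.

\subsection{Polynomial Phases}(Proof of Theorem~\ref{thm:poly})

Let $p$ be an odd prime and $q=p^{d+1}$. Put $g(n)=e(-\bar n/q)$ if $n\equiv1\pmod p$, and
$g(n)=0$ otherwise. For $n\equiv1\pmod p$,
\[\sum_{j\bmod p}g\big(n(1+jp^d)\big)=g(n)\sum_{j\bmod p}e(j\bar n/p)=0.\]
So $g$ is orthogonal to all imprimitive characters, that is, $g\in\PP_q$. For the same $n$
we have $\bar n\equiv\sum_{l=0}^d(1-n)^l\pmod q$. Hence, for every integer $n$,
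\[g(n)=\frac1p\sum_{j\bmod p}e\Big(\frac{j(n-1)}p-\frac1q\sum_{l=0}^d(1-n)^l\Big),\]
and $g$ has type $(d,1)$. Moreover $\varrho(q)\ll1$ and
\[g^*(1)=\frac{p^d}{\sqrt q}=q^{\frac12-\frac1{d+1}}.\]

Suppose that the theorem fails for some $c<\frac12-\frac1{d+1}$, which we may take to be
positive. Then Lemma~\ref{lem:majorant} applies with $V(u)=C_1(\log(u+e))^c$ for a large
constant $C_1$, and it gives
\[q^{\frac12-\frac1{d+1}}\ll q^{c(1+\delta)}\log q.\]
For small $\delta$ this is false as $p\to\infty$, which proves the theorem.

\end{document}
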